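# Cubical type theory is conservative over homotopy type theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Cartesian and De Morgan cubical type theory, with their judgmental computation rules, are conservative over homotopy type theory. The theories have cumulative univalent universes, natural numbers, W-types, the circle and pushouts. More strongly, every cubical term whose type comes from homotopy type theory is path-equal to the translation of a term of homotopy type theory. We also prove that every model of homotopy type theory is weakly equivalent to a model of either cubical theory.

## 1. Introduction

Cubical type theory [CCHM, ABCHFL] was designed to make univalence compute. The normalization theorem of Sterling and Angiuli [SA] shows that it does. This leaves open whether it proves the same theorems as the homotopy type theory of [UF]. Kraus [K] calls this conservativity conjecture "one of the central open problems of homotopy type theory".

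The closest previous results are these.

- Cavallo and Sattler [CS] prove that adding a reversal to a self-dual interval is conservative for *opaque* cubical theories. These omit the computation rules of the Kan operations, and those of eliminators at path constructors.
- Kraus [K] proves in two-level type theory that a form of gluing is equivalent to univalence, and proposes an approach to the conjecture.
- Homotopy canonicity [KS, B, CHS] controls closed natural numbers.
- Several cubical theories have models in ∞-groupoids; see [ACCRS, CS]. The De Morgan case is left for future work in [CS].

Write HoTT and CTT for the theories specified in §2, where CTT is either the Cartesian or the De Morgan theory. Let ι : HoTT → CTT be the standard translation.

**Theorem A.** Let Γ be a context of HoTT.

1. For every type Γ ⊢ A of HoTT and every cubical term ιΓ ⊢ t : ιA, there are a term Γ ⊢ a : A of HoTT and a cubical path from ιa to t.
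2. Every cubical type ιΓ ⊢ B is equivalent to ιA for some type Γ ⊢ A of HoTT.

Thus ι is a weak equivalence in the sense of [KL]. In particular, **HoTT, Cartesian CTT and De Morgan CTT prove exactly the same statements of HoTT.** This remains true after adding any axioms expressible in HoTT, since the finitely many used in a proof can be put in Γ.

**Theorem B.** Every contextual model of HoTT is connected by a span of weak equivalences to a model of CTT, restricted to its contexts of term variables.

Any of the inductive types other than Id may be omitted from both theories. Theorem B then applies, for example, to Voevodsky's simplicial model, and gives a model of the De Morgan theory in ∞-groupoids.

**Method.** In a cubical presheaf topos, the terms of a HoTT type A form a set Tm A. We turn it into a space TA by nullifying the sets Tm D for all provably contractible D. Because Tm A is representable, this operation commutes with products over Tm A (Lemma 3). It follows that the universe of spaces of the form TA is itself null (Lemma 4), which disposes of all higher coherence problems. We make this universe a strict model of CTT and compare it with HoTT by a logical relation.

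The glued topos and the use of realignment follow [SA]. Giving syntax its correct homotopy type before gluing is the strategy of [KS, B]. The logical relation is modelled on those of [Sh, TTS].

The metatheory is ZFC with enough Grothendieck universes. We do not treat general schemas of indexed or higher inductive types.

## 2. The theories

As in [SA], syntax means the initial model, so terms are taken up to judgmental equality. Both theories have:

- Π, Σ and 1, with η-rules;
- inductive types Id, 0, +, ℕ, W, S¹ and pushouts, which eliminate into all types;
- Tarski universes U₀, U₁, …, each closed under all type formers and containing the smaller universes.

The lifts Uᵢ → Uⱼ and the decoding maps commute judgmentally with each other and with all type formers. We suppress them in the notation.

**HoTT.** Eliminators compute judgmentally on point constructors, including refl, and propositionally on path constructors. Function extensionality and univalence are axioms.

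**CTT.** There are an interval 𝕀, face formulas, systems, path types, Glue types, and Kan operations hcom and coe. Interval terms and face formulas mention only interval variables, and logically equivalent face formulas are equal. The computation rules are as follows.

1. Π, Σ, 1, Path and Glue have their usual rules [ABCHFL, CCHM, CHM]. In a universe, hcom computes to a Glue type. On the closed types Uᵢ, 0, ℕ and S¹, coe is the identity.

2. Id is Swan's identity type [CCHM, §9.1]. Its constructor takes an element of sw(x,y), which is a path from x to y labelled by a cofibration on which it is constant. The term refl has label ⊤. On the constructor, J computes to a composite that reduces to the given method where the label holds. The Kan operations of sw act on the path as in Path. Their result has the prescribed label where its value is prescribed, and label ⊥ elsewhere.

3. At the *data types* Id, 0, +, ℕ and W, eliminators compute on constructors and Kan operations commute with constructors. For example, hcom(suc∘u) = suc(hcom u). For W, write āⱼ for the filler of the first argument, and y_k for y coerced from s to k along j ↦ B(āⱼ). The rules are

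   coe^{r→s} sup(a,f) = sup(ā_s, λy. coe^{r→s} f(y_r)),

   hcom^{r→s}(i. sup(aᵢ,fᵢ)) = sup(ā_s, λy. hcom^{r→s}(i. fᵢ(yᵢ))).

4. At S¹ and pushouts, hcom is an additional constructor. Eliminators compute judgmentally on points, paths and hcom. Coercion in pushouts is given by structural recursion, as in [CHM, CH].

The translation ι is the identity on the common part. It gives path constructors the label ⊥. It sends the axioms, the higher eliminators and their propositional computation rules to the standard cubical derivations.

We use Cartesian notation. A *Kan problem* is an input to hcom or coe. It has a *cap*, its value at r, and a cofibration on which its solution is prescribed. Varying s gives a *filler* from the cap to the solution. For the De Morgan theory, take r = 0 and s = 1, replace the condition r = s in coe by the cofibration argument of transp, and obtain fillers using connections. Nothing else changes.

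## 3. The glued topos

### 3.1 The site

Let 𝒞 be the category of HoTT contexts, □ the cube category of CTT, and 𝒟 the category of CTT contexts without cofibration assumptions. Define ν : 𝒞×□ → 𝒟 by ν(Γ,n) = 𝕀ⁿ.ιΓ.

The category 𝒢 contains 𝒟 and 𝒞×□ as disjoint full subcategories. We call their objects *open* and *closed stages* respectively. A map Δ → (Γ,n) is a map Δ → ν(Γ,n), and there are no maps from closed to open stages. We work in presheaves on 𝒢. The proposition Syn holds exactly at open stages.

The interval 𝕀 is represented by (1,1). A face formula defines the sieve of maps that make it true, and these sieves form 𝔽 ⊂ Ω. We also use a larger object Cof ⊂ Ω. A sieve is a *cofibration* if:

- on maps from open stages, it is defined by a face formula; and
- on maps (γ,f) between closed stages, membership does not depend on γ.

Let Ty(Δ) be the set of cubical types over Δ, and Ty(Γ,n) the set of HoTT types over Γ. Restriction from closed to open stages uses ι. Define Tm in the same way. We use four facts.

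**(G1)** 𝕀 is tiny and 0 ≠ 1. Cof contains 𝔽 and Syn, and is closed under ∨, dependent ∧, and ∀ over 𝕀.

Tininess holds because the product of a stage with 𝕀 is a stage. The closure properties are checked on each of the two defining conditions.

**(G2)** (Ty,Tm) is a model of HoTT in higher-order abstract syntax. For instance, Tm Π(A,B) ≅ Π_{a:Tm A} Tm(B a). Under Syn it is the restriction along ι of a model of CTT, the *syntactic model*.

Indeed, Tm → Ty is representable, with context extensions Δ.A and (Γ.A,n). So functions out of Tm A are expressions with one more variable [H]. For the second assertion, a context Δ,φ is covered by finitely many faces, each isomorphic to an object of 𝒟. By the rules for systems, partial elements on φ are therefore exactly terms in context Δ,φ.

**(G3)** In any context Ξ with A : Ty, the functor Π_{a:Tm A} from objects over Ξ.Tm A to objects over Ξ has a right adjoint. The constant-function maps identify 𝕀, Cof and 2 with their powers by Tm A.

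This functor is evaluation at the extended stage. It is thus a restriction functor between presheaf categories, and has a right adjoint. Extending a stage by A does not change 𝕀, Cof or 2.

**(G4)** For every A : 𝕀 → Ty, either Syn holds or A is constant.

This holds because Ty(Γ,n) does not depend on n.

For Theorem B, let 𝒞 instead be the given model and let 𝒟 be empty. Then Syn = ⊥, and everything through §8 applies unchanged.

### 3.2 The internal language

We argue in the extensional internal language and call its types *sets*. Equality = is strict. All constructions are functions of their parameters, so they are stable under substitution. Indexed quotient inductive types exist [FPS].

There are cumulative universes with *realignment*: if a set is isomorphic under a proposition to a given partial set, it can be replaced by an isomorphic set that equals the partial set there [OP, SA]. By successive realignment, constructions that preserve smallness can be made to commute strictly with the universe inclusions. We always do this.

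By (G1) and [OP, LOPS, ABCHFL], there are cumulative univalent universes V₀ ⊂ V₁ ⊂ … ⊂ V_ω ⊂ V_{ω+1} classifying families with hcom and coe relative to Cof. We call their elements *spaces*. They are closed under 1, Π, Σ, Path and Glue, with Kan operations given by the formulas of CTT. We write x ∼ y for path spaces and use ordinary homotopy type theory for spaces. Under Syn, each Tm A is a space.

A family of sets is *extensible* if it has an operation extending partial elements defined on cofibrations. Contractible spaces are extensible, and extensible families are families of contractible spaces.

If a Kan problem in a family of spaces already has a filler on a cofibration χ, we can solve it compatibly by composing with that filler as a further face on χ. We call this *adding a face*.

**Lemma 1.** A product of spaces indexed by a closed set, or by Tm A, is a space.

*Proof.* Define hcom pointwise, and likewise coe for a closed index set. Consider coercion along a line (Aᵢ,Zᵢ). Under Syn, use the usual formula for Π. If A is constant, coerce pointwise and add a face on Syn to agree with the first answer. The two cases agree on their overlap, and they cover by (G4). ∎

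## 4. The space of terms

Let 𝒦 be the closed set of types D : Ty equipped with a centre d₀ and a HoTT proof of contractibility. A space Z is *local* if the constant-function map Z → (Tm D → Z) is an equivalence for every D ∈ 𝒦. Locality is an h-proposition.

By the usual arguments for nullification [RSS], local spaces include all h-propositions and are closed under products, Σ and path spaces. Under Syn every space is local, because Tm D is then a contractible space.

For a set X, let LX be the quotient inductive type with these constructors:

- η(x), for x : X;
- a formal hcom, with its boundary equations;
- hub(D,f), for D ∈ 𝒦 and f : Tm D → LX;
- spoke(D,f,d,i), for d : Tm D and i : 𝕀, equal to hub(D,f) at i = 0 and to f(d) at i = 1.

Define ‖X‖ in the same way, with the single set 2 in place of the sets Tm D. Put **TA = L(Tm A)**.

**Lemma 2.** TA is a local space in V₀. If a family X has coercion, then ‖X‖ is a space and an h-proposition.

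*Proof.* Both have hcom. For a line A, define t : Tm A_r → L(Tm A_s) by cases using (G4). Under Syn put t(a) = η(coe^{r→s} a). If A is constant, put

t(a) = hcom^{r→s} [Syn ↦ j. η(coe^{r→j} a)] (η a).

The cases agree on their overlap, and t = η when r = s. Extend t to a map that preserves hcom, hub and spoke. This is a coercion for TA. For ‖X‖, extend η∘coe in the same way.

The constant-function map of TA has the retraction given by evaluation at d₀, and the homotopy section hub. So TA is local. Any two points of ‖X‖ are joined through a hub. ∎

The next lemma is an induction principle for L under a binder.

**Lemma 3.** Let X_a be sets indexed by a : Tm A. Let Z be a family of local spaces over Π_a LX_a, and suppose given z(x) : Z(η∘x) for every x : Π_a X_a. Then Z has a section s with s(η∘x) = z(x).

The same holds for ‖−‖ when Z is a family of h-propositions.

*Proof.* Work in the context of all the data in the statement. Write Π for Π_{a:Tm A}, write √ for its right adjoint, and let W be the family LX_a. Regard Z as an object over ΠW. Pull back √Z → √ΠW along the adjunction unit W → √ΠW to obtain q : Y → W.

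For any E → W, lifts E → Y correspond naturally to lifts ΠE → Z of ΠE → ΠW. In particular, the identity of Y gives elements ε(y) : Z(q∘y) for y : ΠY.

We make Y an algebra for the constructors of L, with q a homomorphism. Initiality then gives a section of q, whose transpose is s.

By transposition, the task for each constructor is as follows. We are given an a-indexed family of arguments, with the recursive ones in Y. We must produce an element of Z over the resulting element of ΠW, respecting the boundary equations. By (G3), arguments in 𝕀 and Cof do not depend on a.

For η, use z. For hcom, ε turns the family of boxes into a box in Z, which we compose along the formal filler.

For hub and spoke, we are given D_a ∈ 𝒦 and f_a : Tm D_a → Y_a. By function extensionality in HoTT, the type D′ = Π(A,D) is contractible, say with centre e₀. For e : Tm D′ put

- h = λa. hub(D_a, q f_a),
- H(e,i) = λa. spoke(D_a, q f_a, e a, i),
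- g(e) = ε(λa. f_a(e a)), an element of Z(H(e,1)).

Coerce g(e) backwards along H(e,−) to get g′(e) : Z(h). Since Z(h) is local, there are paths g′(e₀) ∼ g′(e). Assign g′(e₀) to the hub. Composing these paths with the coercion fillers gives paths from g′(e₀) to g(e) over H(e,−). Assign these to the spokes.

For ‖−‖, the same proof works with Π_a 2 = 2 in place of Tm D′. ∎

Taking A = 1 gives ordinary induction for L and ‖−‖. The second assertion also gives a *choice principle*: when proving an h-proposition from Π_{a:Tm A} ‖X_a‖, we may assume an element of Π_a X_a.

Apply locality of TA to the map (b,p) ↦ ηb on the terms of the contractible type Σ_b Id(a,b). This shows that

(∗) every p : Tm Id(a,b) gives a path ηa ∼ ηb.

By induction, T therefore sends HoTT equivalences to equivalences of spaces.

Put Tyⱼ = Tm Uⱼ for j < ω, and Ty_ω = Ty. For j ≤ ω define

ρⱼ(X) = ‖ Σ_{A:Tyⱼ} (TA ≃ X) ‖,  Repⱼ = Σ_{X:V_ω} ρⱼ(X).

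The set inside the truncation has coercion along X, keeping A fixed. So these are spaces. Call X *representable* if ρ_ω(X) holds. Representable spaces are local.

**Lemma 4.** Repⱼ is local.

*Proof.* By univalence, the path spaces of Repⱼ are spaces of equivalences between local spaces, so they are local. Hence Repⱼ → (Tm D → Repⱼ) is an embedding, and its fibres are h-propositions.

We show that the fibre over a family X is inhabited. By the choice principle, we may assume B : Tm D → Tyⱼ and equivalences T(B d) ≃ X(d). Transport in HoTT along the contraction of D gives equivalences B(d₀) ≃ B(d). Applying T and univalence, X is homotopic to the constant family T(B d₀). ∎

## 5. Correspondences

Call u : Tm A → X a *unit* if X is a local space and, for every local family Z over X, the restriction map Π_x Z(x) → Π_a Z(u a) has a homotopy section. Applying this to path families shows that restriction is then an equivalence.

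The map η is a unit. Consequently, the units are the maps homotopic to e∘η for an equivalence e : TA ≃ X. Under Syn, units are equivalences.

A *correspondence* R : A ⋈ X consists of

- spaces R(a,x), for a : Tm A and x : X;
- an equivalence e : TA ≃ X;
- equivalences R(a,x) ≃ (u a ∼ x), where u = e∘η.

We call a and x *related* when an element of R(a,x) is given. By Lemma 1 and univalence, correspondences form a space equivalent to TA ≃ X. Every unit gives a correspondence, its *graph* u a ∼ x.

**Lemma 5.** Let R : A ⋈ X.

1. For every a, the space Σ_x R(a,x) is contractible.
2. When proving an h-proposition, we may assume that a given x is related to some a. We may also assume that a given Y : X → Repⱼ comes with B : Tm A → Tyⱼ and correspondences B(a) ⋈ Y(x) for all r : R(a,x).
3. If A is an h-proposition in HoTT, then X is an h-proposition and every a is related to every x. If A is contractible in HoTT, then X is contractible.
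4. Suppose A is contractible in HoTT. Let Q be a family of representable spaces over the set Σ_{a,x} R(a,x), and let q₀ : Q(z₀). Then Q has a section s with q₀ ∼ s(z₀).

*Proof.* Part 1 is contractibility of singletons. The first claim of part 2 is induction along u. For the second, the choice principle gives B with T(B a) ≃ Y(u a), and we transport along r. Part 3 follows from (∗) by induction.

For part 4, every z = (a,x,r) is joined by a path to the point σ(a) over a given by the centre in part 1. By Lemma 4, Q∘σ is homotopic to a constant family Q₀. This gives equivalences e_z : Q(z) ≃ Q₀. Put s(z) = e_z⁻¹(e_{z₀} q₀). ∎

**Lemma 6.** Let R : A ⋈ X, and let R′_r : B(a) ⋈ Y(x) for each r : R(a,x).

1. R_Σ((a,b),(x,y)) = Σ_r R′_r(b,y) is a correspondence Σ(A,B) ⋈ Σ_x Y(x).
2. R_Π(f,g) = Π_{a,x,r} R′_r(f a, g x) is a correspondence Π(A,B) ⋈ Π_x Y(x).
3. For r : R(a,x) and r′ : R(b,y), there is a correspondence R_{r,r′} : Id(a,b) ⋈ (x ∼ y). When b = a and y = x, we have R_{r,r′}(refl,refl) ≃ (r ∼ r′).
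4. For i < ω, the map T : Tyᵢ → Repᵢ is a unit.

*Proof.* The hypotheses give units v_a : Tm(B a) → Y(u a). Every Y(x) is local, by induction along u.

(1) The map (a,b) ↦ (u a, v_a b) is a unit: extend a section first along each v_a, and then along u. The description of paths in a Σ-type identifies its graph with R_Σ.

(2) By Lemma 3, the map Tm Π(A,B) ≅ Π_a Tm(B a) → Π_a T(B a) is a unit. Moreover,

Π_a T(B a) ≃ Π_a Y(u a) ≃ Π_x Y(x).

Contracting (x,r) by Lemma 5(1) identifies R_Π with the graph of the composite.

(3) Fix a. By Lemma 4, the family b ↦ T Id(a,b) extends along η to E : TA → Rep_ω. By part 1, the total space of E corresponds to Σ_b Id(a,b), so it is contractible. Hence transport of η(refl) gives equivalences (ηa ∼ z) ≃ E(z). Inverting them yields units

κ : Tm Id(a,b) → (ηa ∼ ηb), with κ(refl) ∼ refl.

Regard r and r′ as paths, and take the graph of p ↦ r⁻¹ · e(κ p) · r′. The last assertion follows from the groupoid laws.

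(4) By Lemma 4, T extends to τ : T Uᵢ → Repᵢ. Define equivalences as bi-invertible maps. Parts 1–3 give correspondences Equiv(A,B) ⋈ (TA ≃ TB). By part 1, the space Σ_z (TA ≃ τz) therefore corresponds to Σ_{B:Uᵢ} Equiv(A,B), which is contractible by univalence in HoTT.

So the fibre of τ over each TA is contractible. Since contractibility is an h-proposition, all its fibres are. ∎

There is also an evident correspondence 1 ⋈ 1. Together with Lemma 5(2), this shows that ρⱼ is closed under 1, Σ, Π, path spaces and equivalence. In particular, the spaces R(a,x) are representable.

### Inductive types

Let F be one of 0, +, ℕ, W, S¹ and pushout, with parameters b consisting of representable spaces, families and maps. An *algebra* is a space with the point and path constructors of F.

The space Hom(Y,Z) consists of maps together with paths witnessing preservation of point constructors, and squares for path constructors. For a family P over Y with methods m, its dependent version is the space Sec(P,m) of *weak sections* (s,β).

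Call Y *initial* if it is representable and Hom(Y,Z) is contractible for every algebra Z with carrier of the form TA. The same then holds for all representable Z. The standard arguments [AGS, So] show:

- Initiality is invariant under equivalence of algebras, and the space of initial algebras is an h-proposition.
- If Y is initial and P is representable, then Sec(P,m) is contractible. Indeed, it is the fibre of Hom(Y,ΣP) → Hom(Y,Y) over the identity.
- In HoTT, the analogous types Hom and Sec for the inductive type itself are contractible.

**Lemma 7.** If b is related to HoTT parameters b₀, then an initial algebra exists. Every initial algebra Y has a correspondence F(b₀) ⋈ Y that relates the constructors.

*Proof.* Apply Lemma 5(4) to Σ_c Id(a,c) ⋈ Σ_y (x ∼ y). This is a path induction principle for related identifications. It shows that concatenation, inversion, and the action of related functions on paths preserve relatedness.

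With Lemma 6, it follows that the HoTT types of algebra structures and of homomorphisms correspond to the spaces of the same names. Here we rewrite squares as paths between composites.

Put Y = T F(b₀). By Lemma 5(1), it has an algebra structure related to the constructors of F(b₀). Let Z be an algebra on some TA. To show that Hom(Y,Z) is contractible, we may assume by Lemma 5(2) that Z is related to a HoTT algebra Z₀. Then Hom(F(b₀),Z₀) ⋈ Hom(Y,Z), and Lemma 5(3) applies. So Y is initial.

Any other initial algebra is joined to Y by a path. Transport the correspondence and the constructor witnesses along it. ∎

## 6. Making computation rules strict

We consider signatures, possibly indexed, consisting of point constructors and optionally the path constructors of S¹ or pushouts and a formal hcom. A *displayed algebra* is a family with methods for all constructors, respecting the boundary equations. A section is *strict* if it commutes with every constructor up to strict equality. Weak sections are as above, with no condition at hcom.

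**Lemma 8.** Let Y be an algebra of spaces, and let θ be ⊥ or Syn. There is an algebra of spaces Yᶜ with a strict homomorphism Yᶜ → Y that is an equivalence and is the identity under θ. It has the following properties.

1. Every displayed algebra over Yᶜ that is extensible, and is a singleton under θ, has a strict section.
2. Let a displayed algebra P of spaces have a weak section (s,β). Suppose that under θ, s is strict and β is constant. Then P has a strict section s′ that equals s under θ. There is a homotopy s′ ∼ s whose value at non-recursive point constructors is β.

*Proof.* Generate a quotient inductive family Y′(y), for y : Y, by:

- the constructors of the signature, displayed over those of Y;
- ext(φ,v) : Y′(y), for a partial element v of Y′(y) on φ : Cof, with ext(φ,v) = v on φ;
- under θ, a point to which every element is equal.

Put Yᶜ = Σ_y Y′(y), realigned to equal Y under θ. Since Y′ is extensible, Yᶜ is a space and the projection is an equivalence. Part 1 is the induction principle of Y′.

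For part 2, let Q(x) be the set of pairs (p,h), with p : P(x) and h : p ∼ s(x), that equal (s x, refl) under θ. It is extensible because singletons are contractible and θ is a cofibration.

Make Q a displayed algebra. On first components use the methods of P. Define second components as follows.

- At a non-recursive point or path constructor, use β.
- At a recursive point constructor, apply the method to the given paths and concatenate with β, adding the constant face on θ.
- At hcom, the method of P gives a filler pⱼ over the formal filler xⱼ. Compose the given paths in the family j ↦ (pⱼ ∼ s(xⱼ)), again adding the constant face on θ.

These definitions respect the boundary equations. Part 1 gives s′ and the homotopy. ∎

We call Yᶜ the *resolution* of Y. It lies in Vᵢ whenever Y and the signature are small of level i.

## 7. A strict cubical model

**Proposition 9.** There is a model M of CTT, with interval 𝕀 and face formulas 𝔽, whose types are representable spaces and whose i-th universe is equivalent to Repᵢ. Under Syn, M equals the syntactic model.

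The proof occupies this section.

### 7.1 Types and levels

Under Syn, η : Tm A → TA is an equivalence. So each A : Tyⱼ has a canonical witness pⱼ(A) : ρⱼ(Tm A).

For i ≤ ω, let Mᵢ be the set of tuples

A : Syn → Tyᵢ,  X : Vᵢ,  pⱼ : ρⱼ(X) for i ≤ j ≤ ω,

such that X = Tm A and pⱼ = pⱼ(A) under Syn. Realign Mᵢ to equal Tyᵢ under Syn.

The types of M are the elements of M_ω, and the terms of a type are the elements of its space X. The i-th universe has underlying set Mᵢ. Lifting and decoding forget the lower witnesses.

For each type former we will construct a space from parameters in M_ω. It will equal the syntactic one under Syn, lie in Vᵢ when the parameters do, and satisfy ρⱼ when they do.

The witnesses are then supplied uniformly. Since ρⱼ(X) is an inhabited h-proposition, we can choose pⱼ to extend the canonical witness on Syn. For Glue along φ, we also extend the witness of the given partial type on φ. These two prescriptions agree on their overlap.

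We make this choice once for each j, as a function of the images of the parameters in Mⱼ. Lifting and decoding therefore commute strictly with every type former.

### 7.2 Π, Σ, 1, Path, Glue and universes

For the first five, use the corresponding space in V_ω. It satisfies ρⱼ by §5; for Glue, this is because it is equivalent to its base.

Under Syn, the β- and η-rules identify its underlying set with the terms of the syntactic type. Realign along this isomorphism, using the identity on φ in the case of Glue. The Kan operations are given by the formulas of CTT. So they satisfy its computation rules, and agree under Syn with the syntactic operations. This step is the same as in [SA].

For i < ω, the space Σ_{X:Vᵢ} Π_{j≥i} ρⱼ(X) is equivalent to Repᵢ. Under Syn, the canonical map from Tyᵢ to it is an equivalence, by Lemma 6(4). The set Mᵢ is isomorphic to the Glue type of this equivalence along the cofibration Syn.

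Hence Mᵢ is a space in V_{i+1}, and Mᵢ ≃ Repᵢ ≃ T Uᵢ. Replace its Kan operations by those CTT prescribes: coe is the identity, and hcom uses the Glue former of M. These agree with the syntactic operations under Syn. Changing Kan operations does not change paths or homotopy equivalences.

### 7.3 Inductive types and their eliminators

Fix an inductive former F with parameters in M_ω.

We treat Id(x,y) as a data type with one non-recursive constructor, whose argument lies in sw(x,y), with labels in Cof. The projection sw(x,y) → (x ∼ y) has extensible fibres, by dependent conjunction. So sw(x,y) is representable, and an algebra is initial exactly when its constructor is an equivalence.

In every case, the space of initial algebras with carrier in V₀ is contractible. For F other than Id, this follows from Lemmas 5(2) and 7. Their carriers satisfy ρⱼ when the parameters do.

Under Syn, the syntactic inductive type is an initial algebra, since its universal property is provable in CTT. Extend this partial element to an initial algebra Y. Let X be its resolution with θ = Syn. For S¹ and pushouts, we include hcom in the signature and interpret it in Y by the Kan operation of Y.

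Then X is initial, and X and its constructors equal the syntactic ones under Syn.

Given a motive P : X → M_ω and methods, the space of weak sections is contractible. Under Syn it contains the syntactic eliminator with constant β. Extend this element and apply Lemma 8(2). The method for formal hcom is composition in P. For Id, the method is the right-hand side of the rule for J.

The resulting eliminator satisfies all its computation rules and extends the syntactic one.

### 7.4 Kan operations of inductive types

It remains to replace the provisional Kan operations of X. For closed types, take coe to be the identity. For S¹ and pushouts, take hcom to be the formal constructor.

For each remaining operation, let K(x) be the set of functions that solve all its problems with cap x and agree with the syntactic operation under Syn. This family is a singleton under Syn. It is extensible, by adding faces to the provisional operation.

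By Lemma 8(1), it suffices to make K a displayed algebra in a way that enforces the computation rules. For coe, the rules are a structural recursion on the cap, and so already provide this structure.

For hcom at a data type, the rule applies only when the whole box is built by one constructor. We must show that this condition is a cofibration.

Let c be the copairing of the constructors. Write ●B for the pushout of B ← B×Syn → Syn. It is a singleton under Syn and agrees with B at closed stages. Let Dec(x) be the set of cofibrations δ ≥ Syn equipped with a partial element of ●{w | c(w) = x} on δ.

The family Dec is a singleton under Syn. It is extensible: an element (δ,w) defined on φ extends to one with cofibration Syn ∨ (φ ∧ δ). It is a displayed algebra by c(w) ↦ (⊤,w). So it has a strict section.

This section shows that at closed stages c is injective, and that x lies in its image exactly when δ(x) holds. Since δ(x) is a cofibration, whether x is built by a given constructor is unchanged by restriction along maps (γ,id).

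For an hcom problem with side faces on φ, let ψ be the proposition

"Syn holds, or φ ∈ 𝔽 and the box factors through one constructor."

At a closed stage with φ ∈ 𝔽, the domain of the box is a finite union of faces. These faces and their nonempty intersections are closed stages with the same 𝒞-component. So the factorization is unique, can be tested face by face, and exists independently of γ. Thus ψ is a cofibration.

On ψ the solution is prescribed, by the syntactic operation in the first case and by the computation rule in the second. The prescriptions agree on their overlap, because the syntax satisfies the rule. At a cap c(w), the recursive calls of the rule have recursive arguments of w as their caps. Using this prescription on ψ and adding a face therefore defines the required method for K.

This proves Proposition 9. ∎

## 8. The logical relation

Regard M as a model of HoTT along ι.

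**Proposition 10.** Correspondences form a model of HoTT displayed over the product of (Ty,Tm) and M. Its types over (A,X) are the correspondences A ⋈ X, and its terms over (a,x) are the elements of R(a,x).

*Proof.* **Π, Σ and 1.** Use the relations of Lemma 6 and the singleton relation. The β- and η-rules hold by their definitions.

**Universes.** Relate A : Tyᵢ and X : Mᵢ by the space of Vᵢ-valued correspondences A ⋈ X. This space lies in V_{i+1} and is equivalent to TA ≃ X. By Lemma 6(4) and §7.2, it defines a correspondence Uᵢ ⋈ Mᵢ.

Decoding and lifting act by inclusion on correspondences. Every other former is defined once, at level ω, and preserves Vᵢ-valued relations. So the universe equations hold.

**Identity types.** The identity type of M is equivalent to the path space, compatibly with refl. Transfer the correspondences of Lemma 6(3) along this equivalence.

For fixed r : R(a,x), they form an indexed algebra with one constructor, a witness relating refl to refl. Take its resolution with θ = ⊥. The result is still a family of correspondences. Call it R^Id, and call its constructor refl^R.

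Given related motives and methods, consider the family of witnesses relating the two results of J. At refl^R it has an element, because both eliminators compute there to the given related methods. Lemma 5(4), applied to the correspondence of based path spaces, gives a weak section. Lemma 8(2) makes it strict. This interprets J and its computation rule.

By Lemma 6(3), the space Σ_{r′} R^Id_{r,r′}(refl,refl) is contractible. So transport of refl^R gives an equivalence

(†) (r ∼ r′) ≃ R^Id_{r,r′}(refl,refl).

**Other inductive types.** For related parameters, Lemma 7 gives a correspondence between the two inductive types that relates their constructors. Replace it by the graph of its unit, so that it has the correct size.

The witnesses for point constructors make this relation an indexed algebra. For ℕ, for example, its operations are an element of R(0,0) and maps R(n,x) → R(suc n, suc x). Take its resolution with θ = ⊥.

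The witnesses for path constructors lift to the resolved relations. Indeed, the resolution preserves the point constructors, and R^Id is fibrewise equivalent to the relation of Lemma 6(3).

Now fix related motives and methods. Write the HoTT type of weak sections as Σ_{(s,β)} G(s,β). Here β consists of the propositional rules for point constructors, and G is the type of the rules for path constructors. Define G by path induction, so that G(s,refl) is judgmentally the usual path computation rule.

The constructions already made interpret this type as a correspondence. On each side, the eliminator gives an element (ind, refl, γ). The HoTT type is contractible, so by Lemma 5(3) these two elements are related, say by (s^R, β^R, γ^R).

By (†), the pair (s^R,β^R) is a weak section of the family of witnesses relating the two eliminators. Lemma 8(2) replaces it by a strict section s′. This interprets the eliminator and its judgmental rules.

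For S¹ and pushouts, the point constructors are non-recursive. The homotopy of Lemma 8(2) therefore gives a path from (s′,refl^R) to (s^R,β^R). Transporting γ^R backwards along it interprets the propositional computation rule.

**Axioms.** The types of function extensionality and univalence are h-propositions in HoTT. Their two interpretations are related by Lemma 5(3). ∎

## 9. Proofs of the theorems

We first extract actual syntax from correspondences.

**Lemma 11.** Let R : A ⋈ X be globally defined.

1. Every global element x of X is related to a closed term a of A.
2. Every global family Y : X → Rep_ω corresponds, over R, to a type over A in 𝒞.

*Proof.* Each assertion is expressed by a closed strict existential proposition of the topos. Such a proposition is a space, with trivial Kan operations, and is an h-proposition. So it holds by Lemma 5(2).

An existential statement that holds in a presheaf topos has a witness at each stage. The stage (1,0) is terminal, so its witnesses are global. At that stage, the elements of Tm A are the closed terms of A in 𝒞, and the elements of Tm A → Ty are its types over A. ∎

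**Proof of Theorem A.** For a cubical context Δ, let NΔ be the presheaf on 𝒟 of substitutions into Δ. Consider the model of CTT whose contexts are contexts Δ together with a presheaf on 𝒢 extending NΔ. Its substitutions, types and terms are syntactic ones together with semantic ones in M that extend them, and similarly for interval terms and face formulas.

This is a model by Proposition 9. By initiality, its projection to the syntax has a section ⟦−⟧. Thus ⟦t⟧ restricts to t under Syn.

By Proposition 10 and initiality of HoTT, every closed type A has a correspondence R_A : A ⋈ ⟦ιA⟧, and every closed term a is related to ⟦ιa⟧.

For part 1, use Π-types to reduce to the empty context. Given t : ιA, Lemma 11 gives a closed HoTT term a related to ⟦t⟧. It is also related to ⟦ιa⟧. By Lemma 5(1), there is a global path ⟦ιa⟧ ∼ ⟦t⟧. Restricting it to open stages gives a cubical path from ιa to t.

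For part 2, use Σ-types to regard Γ as a single closed type, with unit u. Lemma 11 gives a HoTT type A over Γ corresponding to ⟦B⟧. It also corresponds to ⟦ιA⟧. So for g : Tm Γ,

⟦ιA⟧(u g) ≃ T(A g) ≃ ⟦B⟧(u g).

Spaces of equivalences between local spaces are local, so these equivalences extend along u. Restricting to open stages gives a cubical equivalence ιA ≃ B. ∎

**Proof of Theorem B.** Take 𝒞 to be the given model and 𝒟 to be empty, choosing the universes so that 𝒞 is small. Proposition 9 gives a model of CTT whose contexts are presheaves and whose types are maps into M_ω. Let M° be its contextual category of telescopes of types.

By Proposition 10, telescopes of triples (A,X,R) form a contextual model ℛ of HoTT, with strict projections

𝒞 ← ℛ → M°.

We show that both projections are surjective on types over each context of ℛ, and on terms of each type of ℛ. They are then weak equivalences. Using Σ and Π, we may regard the context as one closed correspondence and the term as closed.

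For ℛ → M°, the two statements are Lemma 11. For ℛ → 𝒞, terms lift by Lemma 5(1). A type B over A lifts because T∘B extends, up to homotopy, along the unit Tm A → X to a family X → Rep_ω, by Lemma 4. ∎
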